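\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cc}{\curvearrowright}

\begin{document}
\title{Divergence of ball and random walk averages in $L^1$\\ for large groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tao showed that the pointwise ergodic theorem fails in $L^1$ for the free group with its standard word metric. We prove that it fails for every word metric on every non-elementary cubulated hyperbolic group, and for every finitely supported generating random walk on a group that virtually maps onto a group with positive first $\ell^2$-Betti number. As a consequence, lazy symmetric random walks on a virtually special group satisfy the $L^1$ ergodic theorem if and only if the group is virtually abelian.
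\end{abstract}

\tableofcontents

\section{Introduction}

Let $T$ be a measure-preserving transformation of a standard probability space $(X,\eta)$. By Birkhoff's theorem, integrability of $f$ is all that is needed for the averages $n^{-1}\sum_{i<n}f(T^ix)$ to converge almost everywhere.

Now let $G\cc (X,\eta)$ be a probability-measure-preserving (pmp) action of a finitely generated group. A probability measure $\nu$ on $G$ acts on functions by
$$(\nu f)(x)=\sum_{g\in G}\nu(g)f(gx).$$
We call a sequence $(\nu_n)$ {\bf pointwise ergodic in $L^p$} if, in every pmp action and for every $f\in L^p$, the functions $\nu_nf$ converge a.e.\ to the conditional expectation of $f$ on the invariant sets. Two sequences are of special interest. The {\bf ball averages} $\beta_n$ are the uniform measures on the balls of a word metric. The {\bf random walk averages} $\mu^{*n}$ are the convolution powers of a fixed measure $\mu$.

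Much is known for $p>1$. Symmetric aperiodic random walks are pointwise ergodic in $L^p$ on every group, by work of Stein, Rota and Oseledets \cite{St61,Ro62,Os65}; see also \cite{JRT94}. Convergence of averages over spheres and balls, up to a parity obstruction, was proved for free groups by Nevo and Stein \cite{NS94} and extended to $L\log L$ by Bufetov \cite{Bu02}. Under additional hypotheses there are versions for hyperbolic groups \cite{FN98} and Fuchsian groups \cite{BKS23}.

For $p=1$, Ornstein \cite{Or68} built a self-adjoint Markov operator whose powers diverge on an integrable function. Tao \cite{Ta15} carried this phenomenon over to the free group with its standard generators, and Bowen and Burton \cite{BB19} to Riemannian balls in $\mathrm{PSL}_2(\R)$. Both constructions use the radial symmetry of the underlying geometry. They leave open what happens for word metrics on other hyperbolic groups, beginning with surface groups, and for general random walks, even on a free group.

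This note answers these questions for a wide class of groups. Radial symmetry is replaced by two soft properties: the averages have positive entropy, and the group has a cocycle with values in the regular representation.

\subsection{The main theorems}

A group is {\bf large} if it has a finite-index subgroup that maps onto the free group of rank two. We call a finitely generated group {\bf $\ell^2$-large} if it has a finite-index subgroup that maps onto a group $Q$ whose first $\ell^2$-Betti number $b_1^{(2)}(Q)$ is positive. Finitely generated large groups are $\ell^2$-large. So are finitely generated groups with infinitely many ends, and some torsion groups \cite{Os09}.

\begin{thm}\label{thm:balls}
Let $G$ be an $\ell^2$-large hyperbolic group, and let $\beta_n$ be the ball averages for any finite symmetric generating set. There exist an essentially free ergodic pmp action $G\cc(X,\eta)$ and a nonnegative $f\in L^1(X,\eta)$ such that $\sup_n(\beta_nf)(x)=\infty$ for a.e.\ $x$.
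\end{thm}

\begin{thm}\label{thm:walks}
Let $G$ be an $\ell^2$-large group, and let $\mu$ be any finitely supported probability measure whose support generates $G$. There exist an essentially free ergodic pmp action $G\cc(X,\eta)$ and a nonnegative $f\in L^1(X,\eta)$ such that $\sup_n(\mu^{*n}f)(x)=\infty$ for a.e.\ $x$.
\end{thm}

In both theorems the averages of $f$ diverge almost everywhere, and the weak type $(1,1)$ maximal inequality fails. The measure $\mu$ need not be symmetric.

For examples, let us call a finitely generated group {\bf virtually special} if it has a finite-index subgroup that embeds in a finitely generated right-angled Artin group. Such a group is either large or virtually abelian \cite{AM15}. Coxeter groups are virtually special \cite{HW10}. So are hyperbolic groups that act properly and cocompactly on a CAT(0) cube complex \cite{Ag13,HW08}. Theorem \ref{thm:balls} therefore applies to every word metric on a non-abelian free group, on the fundamental group of a closed hyperbolic surface or $3$-manifold, or on a non-elementary hyperbolic Coxeter group.

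In the other direction we prove the following. Call $\mu$ {\bf admissible} if it is symmetric and its support is a finite generating set containing the identity.

\begin{thm}\label{thm:positive}
Suppose $G$ has a normal subgroup $H$ with Kazhdan's property $\mathrm{(T)}$ such that $G/H$ is virtually nilpotent. Then $(\mu^{*n})$ is pointwise ergodic in $L^1$ for every admissible $\mu$.
\end{thm}

Ollivier and Wise \cite{OW07} constructed non-elementary hyperbolic groups of this form with $G/H\cong\Z$. So the hypothesis of Theorem \ref{thm:walks} cannot be replaced by ``non-elementary hyperbolic and without property (T)''. Taking $H$ trivial in Theorem \ref{thm:positive}, and combining it with Theorem \ref{thm:walks}, gives a complete answer for virtually special groups.

\begin{cor}
Let $\mu$ be an admissible measure on a virtually special group $G$. Then $(\mu^{*n})$ is pointwise ergodic in $L^1$ if and only if $G$ is virtually abelian.
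\end{cor}

\subsection{A rough overview of the construction}

The examples in \cite{Or68,Ta15,BB19} all rest on Ornstein's idea of a time delay. A portion of the mass is kept on a set of negligible measure and released at a chosen moment, when it can add to the mass released earlier. We use this idea too, but we create all of the delays at once rather than by induction.

First consider the heat equation on a torus $\T^K$ whose coordinates diffuse at very different speeds. Cut the torus into $2^K$ boxes and release the indicator function of each box at its own time. The total mass is $1$. With a suitable schedule, a typical point sees a temperature of order $K$ at the release time of its own box. The task is to imitate this inside an action of a group $Q$ with $b_1^{(2)}(Q)>0$.

The diffusion comes from a cocycle $c:Q\to\ell^2(Q)$. Pairing $c$ with a field of independent Gaussians on $Q$ gives a random map $Q\to\T^K$. Along a random walk, this map looks like Brownian motion.

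The delay comes from entropy. If the walk has entropy $h$, then mass placed on a random set of density about $e^{-hm}$ needs about $m$ steps to spread out. During those steps the mass must not move in the torus. So we switch off the Gaussians on a region around each starting point, which we call its shield. The shields have negligible density. Hence the diffusion resumes, at its usual speed, as soon as the mass has spread out.

\section{Quantitative counterexample}

Let $(\nu_n)$ denote either of the sequences in Theorems \ref{thm:balls} and \ref{thm:walks}. Both theorems follow from the next lemma, by the product argument used in \cite{Ta15,BB19}.

\begin{lem}\label{lem:quant}
There is $\delta>0$ such that for every integer $K\ge1$ there exist a pmp action $G\cc(X,\eta)$ and a function $f\ge0$ with $\|f\|_1=1$ and
$\eta\{\sup_n\nu_nf\ge\delta K\}\ge\delta$.
\end{lem}

\begin{proof}[Proof of Theorems \ref{thm:balls} and \ref{thm:walks} from Lemma \ref{lem:quant}]
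Let $X_k$ and $f_k$ be given by the lemma with $K=4^k$. Let $G$ act diagonally on $X=[0,1]^G\times\prod_{k\ge1}X_k$. The Bernoulli factor makes this action essentially free. Regard each $f_k$ as a function on $X$ and put $f=\sum_k2^{-k}f_k$, so that $\|f\|_1=1$.

The events $\{\sup_n\nu_nf_k\ge\delta4^k\}$ are independent and have probability at least $\delta$. So almost surely infinitely many of them occur. On the $k$th event, $\sup_n\nu_nf\ge\delta2^k$. Therefore $\sup_n\nu_nf=\infty$ a.e. Finally, for almost every ergodic component of the measure on $X$, the action is essentially free, $f$ is integrable and $\sup_n\nu_nf=\infty$ a.e. Any such component will do.
\end{proof}

\section{Reduction to Markov walks}

This section introduces a class of averages that covers both of our sequences and behaves well under passing to finite-index subgroups and quotients.

\begin{defn}
A {\bf Markov walk} on a group $G$ consists of a finite strongly connected directed multigraph with vertex set $\cV$, together with a label $\ell(e)\in G$ and a probability $p(e)>0$ for each edge $e$. The probabilities of the edges leaving each vertex sum to $1$. Let $\varpi$ be the stationary distribution on $\cV$, and let $v_0,e_1,v_1,e_2,\ldots$ be the stationary random path. We write
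$$w_{m,n}=\ell(e_{m+1})\cdots\ell(e_n),\qquad w_n=w_{0,n},$$
and we let $\mu_n$ be the law of $w_n$. Thus $w_{m,n}$ has law $\mu_{n-m}$.

The {\bf loop group} $L_v\le G$ is the set of labels of closed paths at $v$. Here an edge may also be crossed backwards, in which case it contributes $\ell(e)^{-1}$. The groups $L_v$ are all conjugate. The walk is {\bf full} if they have finite index in $G$.
\end{defn}

\begin{lem}\label{lem:markov}
Let $Q$ be a finitely generated group with $b_1^{(2)}(Q)>0$, and consider a full Markov walk on $Q$. For every integer $K\ge1$ there exist a pmp action $Q\cc(X,\eta)$ and a function $f\ge0$ with $\|f\|_1=1$ and
$\eta\{\sup_n\mu_nf\ge K/8\}\ge1/4$.
\end{lem}

To apply this to balls, we need three facts about a non-elementary hyperbolic group with a finite symmetric generating set. Let $B_n$ be the ball of radius $n$ and $q=\lim|B_n|^{1/n}>1$.
\begin{itemize}
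\item (Cannon \cite{Ca84}; see also \cite{CF10}.) There is a finite directed graph, with edges labelled by generators and with an initial vertex from which every vertex can be reached, such that for each $n$ the label map is a bijection from the directed paths of length $n$ starting at the initial vertex onto the sphere of radius $n$.
\item (Coornaert \cite{Co93}.) There is a constant $C$ with $|B_n|\le Cq^n$ for all $n$.
\item (Gou\"ezel, Math\'eus and Maucourant \cite[Theorem 4.3]{GMM18}.) If $L$ is a subgroup of infinite index then $|L\cap B_n|/|B_n|\to0$.
\end{itemize}
The way we use them is standard; compare \cite{CF10,GTT18}. Throughout the paper, $C$ denotes a constant that may change from line to line.

\begin{proof}[Proof of Lemma \ref{lem:quant} from Lemma \ref{lem:markov}]
{\bf Step 1.} \emph{There is a full Markov walk on $G$ with $\mu_n\le C\nu_n$ for all $n$.}

If $\nu_n=\mu^{*n}$, take a single vertex with one loop for each element of the support of $\mu$.

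Suppose $\nu_n=\beta_n$. The group $G$ is non-elementary, because $\ell^2$-large groups are non-amenable. The adjacency matrix of Cannon's graph has spectral radius $q$, and hence so does that of one of its strongly connected components. Restrict to this component. Let $\zeta$ be a positive right eigenvector with eigenvalue $q$, and give an edge $e:v\to v'$ the probability $\zeta(v')/(q\zeta(v))$. Then every path of length $n$ has probability at most $Cq^{-n}$.

Distinct paths of length $n$ from the same vertex have distinct labels, as one sees by prefixing a fixed path from the initial vertex. These labels lie in $B_n$. Therefore $\mu_n\le Cq^{-n}1_{B_n}\le C\beta_n$. Moreover,
$$C\limsup_n\beta_n(L_v)\ge\limsup_n\mu_n(L_v)\ge\limsup_n\Pp(v_0=v_n=v)>0.$$
So $L_v$ has finite index.

\medskip\noindent{\bf Step 2.} \emph{Passing to the quotient.}
Let $G_0\le G$ have finite index and let $\pi:G_0\to Q$ be onto, with $b_1^{(2)}(Q)>0$. Choose a representative $\bar r$ of each coset $r\in G_0\backslash G$, with the identity representing $G_0$. Define
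$$\alpha(r,g)=\pi\big(\bar r\,g\,(\overline{rg})^{-1}\big),\qquad\text{so that}\qquad\alpha(r,gg')=\alpha(r,g)\alpha(rg,g').$$
Form a graph on $\cV\times(G_0\backslash G)$ as follows. For each edge $e:v\to v'$ and each coset $r$, include an edge $(v,r)\to(v',r\ell(e))$ with probability $p(e)$ and label $\alpha(r,\ell(e))$.

The product of $\varpi$ and the uniform measure is stationary and everywhere positive. So each connected component of the new graph is strongly connected. The component of $(v,G_0)$ is a Markov walk on $Q$ with loop group $\pi(L_v\cap G_0)$, and so it is full. Let $\mu_n'$ be its laws and let $\kappa>0$ be its stationary mass.

Apply Lemma \ref{lem:markov} to $(\mu_n')$ to obtain $X$ and $f$. Let $G$ act on $X\times(G_0\backslash G)$ by
$$g(x,r)=\big(\alpha(rg^{-1},g)x,\ rg^{-1}\big),$$
and put $f'(x,r)=f(x)$. Substituting $rw_n$ for $r$ gives
$$\frac1{[G:G_0]}\sum_r(\mu_nf')(x,r)=\frac1{[G:G_0]}\sum_r\E\,f\big(\alpha(r,w_n)x\big)\ge\kappa\,(\mu_n'f)(x).$$
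Hence $\sup_n\mu_nf'\ge\kappa K/8$ on a set of measure at least $1/(4[G:G_0])$. Since $\mu_n\le C\nu_n$, this proves Lemma \ref{lem:quant}.
\end{proof}

From here until the end of \S\ref{sec:end}, we fix $Q$ and a full Markov walk as in Lemma \ref{lem:markov}.

\section{Reduction to the heat equation}

Let $\T^K=\R^K/\Z^K$, with Haar probability measure. Given $\lambda_1,\ldots,\lambda_K>0$, define the {\bf heat semigroup} by $\mathsf H_tF(z)=\E F(z+\zeta_t)$, where $\zeta_t$ is a centered Gaussian vector with covariance $t\operatorname{diag}(\lambda_1,\ldots,\lambda_K)$. The next lemma says that the averages $\mu_n$ can imitate this semigroup, with initial data inserted at any finite set of times.

\begin{lem}\label{lem:heat}
Fix $\lambda_1,\ldots,\lambda_K>0$ and a finite set $\cI\subset[1,2]$ of rational numbers. Let $N$ range over their common denominators. For each $N$ there exist a pmp action $Q\cc(X,\eta)$, a uniformly distributed map $\Theta:X\to\T^K$, and functions $a_s\ge0$ on $X$ for $s\in\cI$, with the following properties.
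\begin{enumerate}
\item Each $a_s$ has integral $1$ and is independent of $\Theta$.
\item For all $s<t$ in $\cI$ and all $F\in L^1(\T^K)$,
$$\lim_{N\to\infty}\big\|\mu_{tN}\big(a_s\cdot(F\circ\Theta)\big)-(\mathsf H_{t-s}F)\circ\Theta\big\|_1=0.$$
\end{enumerate}
\end{lem}

The schedule in the next proof is a non-recursive form of the doubling scheme in \cite{Or68,Ta15,BB19}.

\begin{proof}[Proof of Lemma \ref{lem:markov} from Lemma \ref{lem:heat}]
Let $A\ge2$ be an integer. For $\omega\in\{0,1\}^K$ and $1\le i\le K$, put
$$D_\omega=\prod_{i=1}^K\Big[\frac{\omega_i}2,\frac{\omega_i+1}2\Big),\qquad t_\omega=1+\sum_{i=1}^K\omega_iA^{-2i},\qquad\lambda_i=A^{2i+1}.$$
Write $\omega'\prec\omega$ for the lexicographic order. Suppose $\omega'\prec\omega$ and that they first differ in position $k$. Then $t_\omega-t_{\omega'}$ lies between $\frac23A^{-2k}$ and $\frac43A^{-2k}$. So as $A\to\infty$, the variance $\lambda_i(t_\omega-t_{\omega'})$ tends to $0$ for $i<k$ and to $\infty$ for $i\ge k$. It follows that
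$$\mathsf H_{t_\omega-t_{\omega'}}1_{D_{\omega'}}\to2^{-(K-k+1)}\quad\text{a.e.\ on }D_\omega.$$
For each $k$ with $\omega_k=1$ there are $2^{K-k}$ such $\omega'$. Therefore the function
$$\Psi=\sum_\omega1_{D_\omega}\sum_{\omega'\prec\omega}\mathsf H_{t_\omega-t_{\omega'}}1_{D_{\omega'}}$$
tends to $\frac12\sum_k\omega_k$ a.e.\ on $D_\omega$. This limit is at least $K/4$ on at least half of the torus. Fix $A$ so large that $\Psi\ge K/6$ on a set of measure at least $1/3$.

Apply Lemma \ref{lem:heat} with $\cI=\{t_\omega\}$. Let $f_\omega=a_{t_\omega}\cdot(1_{D_\omega}\circ\Theta)$ and $f=\sum_\omega f_\omega$. By (1), $\|f\|_1=1$. Since each $f_\omega$ is nonnegative,
$$\sup_n\mu_nf\ \ge\ \sum_\omega(1_{D_\omega}\circ\Theta)\sum_{\omega'\prec\omega}\mu_{t_\omega N}f_{\omega'}.$$
By (2), the $L^1$-distance from the right side to $\Psi\circ\Theta$ tends to $0$. So for large $N$ the right side is at least $K/8$ on a set of measure at least $1/4$.
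\end{proof}

\section{Entropy and cocycles}

This section collects the properties of the walk that are needed for Lemma \ref{lem:heat}. They are Markov versions of familiar facts about random walks \cite{Ke59,KV83,EO18}, and we include their proofs.

Let $Q$ act on $\ell^2(Q)$ by $(g\phi)(u)=\phi(g^{-1}u)$. A {\bf cocycle} is a map $c:Q\to\ell^2(Q)$ such that $c(gg')=c(g)+g\,c(g')$. In particular, $c(g^{-1})=-g^{-1}c(g)$. We use the hypothesis $b_1^{(2)}(Q)>0$ in the following form \cite{BV97}: the group $Q$ is non-amenable and has an unbounded cocycle $c$. By taking real or imaginary parts, we may assume that each $c(g)$ is real-valued.

Give $\ell^2(Q)^{\cV}$ the norm $\|\phi\|^2=\sum_v\varpi(v)\|\phi(v)\|^2$. Define a contraction $\cP$ of this space by
$$(\cP\phi)(v)=\sum_{e:v\to v'}p(e)\,\ell(e)\phi(v').$$
Then $(\cP^n\phi)(v)=\E[w_n\phi(v_n)\mid v_0=v]$.

\begin{lem}\label{lem:gap}
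The operator $\cP$ has spectral radius less than $1$. Consequently there is $\tau<1$ such that for all $\phi\in\ell^2(Q)$ and $n\ge0$,
$$\|\E[w_n\phi]\|\le C\tau^n\|\phi\|\qquad\text{and}\qquad\|\E[w_n^{-1}\phi]\|\le C\tau^n\|\phi\|.$$
\end{lem}

\begin{proof}
Suppose the spectral radius is $1$. Because $\cP$ preserves positivity, $1$ belongs to its spectrum. It lies on the boundary of the spectrum, so there are unit vectors $\phi_j$ with $\|\cP\phi_j-\phi_j\|\to0$. Then
$$\E\|\phi_j(v_0)-w_1\phi_j(v_1)\|^2=2-2\operatorname{Re}\langle\cP\phi_j,\phi_j\rangle\to0.$$
So $\|\phi_j(v)-\ell(e)\phi_j(v')\|\to0$ for every edge $e:v\to v'$. Following paths in the graph, we find that $\|\phi_j(v)\|\to1$ and that $\|g\phi_j(v)-\phi_j(v)\|\to0$ for all $g\in L_v$. Thus $L_v$ has almost invariant vectors in a multiple of its regular representation, and so it is amenable. This is impossible because $L_v$ has finite index in $Q$.

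The first estimate follows by applying $\cP^n$ to the constant function $v\mapsto\phi$. The second follows from the first by taking adjoints.
\end{proof}

\begin{lem}\label{lem:entropy}
There is $h>0$ such that $-\frac1n\log\mu_n(w_n)\to h$ almost surely.
\end{lem}

\begin{proof}
Let $p_n(v,v',g)=\Pp(v_n=v',\,w_n=g\mid v_0=v)$. The array $-\log p_{n-m}(v_m,v_n,w_{m,n})$ is nonnegative, integrable and subadditive, and the edge process is ergodic. So by Kingman's theorem, $-\frac1n\log p_n(v_0,v_n,w_n)$ converges almost surely to a constant $h$.

The ratio $\mu_n(w_n)/\big(\varpi(v_0)p_n(v_0,v_n,w_n)\big)$ is at least $1$ and has expectation at most $|\cV|^2$. By Borel--Cantelli it is almost surely at most $n^2$ for all large $n$. This proves the convergence. Lemma \ref{lem:gap}, applied to a point mass, gives $\max_g\mu_n(g)\le C\tau^n$. So $h>0$.
\end{proof}

For a map $\psi$ from the edges to $\ell^2(Q)$, write
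$$S_{m,n}(\psi)=\sum_{j=m+1}^nw_{j-1}\psi(e_j),\qquad\bar\psi=\sum_e|\psi(e)|\in\ell^2(Q),$$
where absolute values are taken pointwise. In particular, if $\psi_0=c\circ\ell$ then
$$S_{m,n}(\psi_0)=c(w_n)-c(w_m)=w_m\,c(w_{m,n}).$$
For $i\le j$, Lemma \ref{lem:gap} gives
\begin{equation}\label{eq:decay}
\E\big|\langle w_{i-1}\psi(e_i),w_{j-1}\psi(e_j)\rangle\big|\le\E\langle\bar\psi,w_{i-1,j-1}\bar\psi\rangle\le C\tau^{j-i}\|\bar\psi\|^2.
\end{equation}
Summing over $i$ and $j$, we obtain
\begin{equation}\label{eq:square}
\E\|S_{m,n}(\psi)\|^2\le C(n-m)\|\bar\psi\|^2,
\end{equation}
where $C$ does not depend on $\psi$.

\begin{lem}\label{lem:cocycle}
After multiplying $c$ by a positive constant, the following hold.
\begin{enumerate}
\item $\|c(w_n)\|^2/n\to1$ in probability.
\item If $w_n'$ is an independent copy of $w_n$ then $\E\big|\langle c(w_n^{-1}),c((w_n')^{-1})\rangle\big|\le C$ for all $n$.
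\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\phi_0(v)=\sum_{e:v\to v'}p(e)c(\ell(e))$. By Lemma \ref{lem:gap} we may define $\phi=(I-\cP)^{-1}\phi_0$. For $e:v\to v'$ put
$$\psi(e)=c(\ell(e))+\ell(e)\phi(v')-\phi(v).$$
Then $\sum_{e:v\to v'}p(e)\psi(e)=0$ for each $v$. So $M_j=w_{j-1}\psi(e_j)$ is a martingale difference sequence, and
$$\sum_{j=1}^nM_j=c(w_n)+w_n\phi(v_n)-\phi(v_0)$$
stays within bounded distance of $c(w_n)$.

For each $r\ge0$, the sequence $(\langle M_j,M_{j+r}\rangle)_{j\ge1}$ is stationary and ergodic. Its mean is $\sigma^2:=\E\|\psi(e_1)\|^2$ if $r=0$, and is zero otherwise. By (\ref{eq:decay}) its terms have $L^1$-norm at most $C\tau^r$. Expand $n^{-1}\|\sum_{j\le n}M_j\|^2$ and apply the mean ergodic theorem for each $r$. Since $\sum_r\tau^r<\infty$, the sum converges to $\sigma^2$ in $L^1$. Hence $\|c(w_n)\|^2/n\to\sigma^2$ in probability.

It remains to see that $\sigma>0$. Let $Q$ act on $\ell^2(Q)$ by the affine isometries $x\mapsto gx+c(g)$. If $\sigma=0$ then $\psi=0$, so $\ell(e)$ sends $\phi(v')$ to $\phi(v)$ for every edge $e:v\to v'$. Then $L_v$ fixes $\phi(v)$, and $c$ is bounded on $L_v$. Because $L_v$ has finite index, $c$ is bounded on $Q$, a contradiction.

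(2) The cocycle identity gives $c(w_n^{-1})=\sum_{j=1}^nw_{j,n}^{-1}\,c(\ell(e_j)^{-1})$. Put $\phi_1=\sum_e|c(\ell(e)^{-1})|$. By Lemma \ref{lem:gap},
$$\big\|\,\E|c(w_n^{-1})|\,\big\|\le\sum_{j=1}^n\big\|\E[w_{j,n}^{-1}\phi_1]\big\|\le C.$$
By independence, the expectation in (2) is at most the square of the left side.
\end{proof}

\section{Shields}

The next lemma constructs the shield $Z_s$ for a delay of $sN$ steps, along with the density $\rho_s$ of the corresponding starting points. Conclusion (3) says that deleting the coordinates in $Z_s$ removes the first $sN$ increments of the cocycle and leaves the later ones intact, up to a negligible error.

\begin{lem}\label{lem:shield}
Let $\cI$ and $N$ be as in Lemma \ref{lem:heat}. For each $s\in\cI$ and each $N$ there exist $\rho_s\in(0,1)$ and a finite set $Z_s\subset Q$ such that the following hold as $N\to\infty$. In (2) and (3), $t\in\cI$ is any element with $t>s$, and $m=sN$, $n=tN$.
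\begin{enumerate}
\item $N\rho_s|Z_s|\to0$.
\item $\Pp\big(\mu_n(w_n)\le\rho_s/N\big)\to1$.
\item $N^{-1/2}\,\big\|1_{Q\setminus Z_s}\,c(w_n)-w_m\,c(w_{m,n})\big\|\to0$ in probability.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:entropy} there are numbers $d=d_N$, with $\sqrt N\le d=o(N)$, such that the event
$$\Omega=\big\{\,|hj+\log\mu_j(w_j)|\le d\text{ for all }j\le2N\,\big\}$$
has probability tending to $1$. Define
$$\rho_s=e^{-hm-2d},\qquad W=\{g:\mu_m(g)\ge e^{-hm-d}\},\qquad Z_s=\bigcup_{g\in W}\{u:|c(g)(u)|\ge1/N\}.$$
We write $\rho=\rho_s$ and $Z=Z_s$ for the rest of the proof.

Each $g\in W$ is a product of $m$ labels, so $\|c(g)\|\le CN$. Thus $g$ contributes at most $CN^4$ points to $Z$. Since $|W|\le e^{hm+d}$, we have $\rho|Z|\le CN^4e^{-\sqrt N}$, which proves (1). On $\Omega$ we have $\mu_n(w_n)/\rho\le e^{-h(t-s)N+3d}$, which proves (2).

The vector in (3) equals
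$$1_{Q\setminus Z}\,c(w_m)-1_Z\,S_{m,n}(\psi_0).$$
To estimate its two terms, let $B\subset Q$ be a finite set and write $\psi_0=\psi_1+\psi_2$, where $\psi_1(e)=1_B\,\psi_0(e)$. Note that $\|\bar\psi_2\|\to0$ as $B$ increases to $Q$.

\medskip\noindent{\bf The first term.} The vector $S_{0,m}(\psi_1)$ is supported in $U=\bigcup_{j<m}w_jB$. So $c(w_m)$ agrees with $S_{0,m}(\psi_2)$ outside $U$. On $\Omega$ we have $w_m\in W$, and hence $|c(w_m)|<1/N$ outside $Z$. Since $|U|\le2N|B|$, it follows that on $\Omega$,
$$\|1_{Q\setminus Z}\,c(w_m)\|\le\frac{\sqrt{2N|B|}}N+\|S_{0,m}(\psi_2)\|.$$

\noindent{\bf The second term.} Let $m'=m+\lceil3d/h\rceil$, which is less than $n$ for large $N$. Then
$$\|1_Z\,S_{m,n}(\psi_0)\|\le\|S_{m,m'}(\psi_0)\|+\|1_Z\,S_{m',n}(\psi_1)\|+\|S_{m',n}(\psi_2)\|.$$
The middle norm is zero unless $w_j\in ZB^{-1}$ for some $j$ with $m'\le j<n$. For such $j$, we have $\mu_j(w_j)\le e^{-hm'+d}\le\rho$ on $\Omega$. Also,
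$$\Pp\big(w_j\in ZB^{-1}\text{ and }\mu_j(w_j)\le\rho\big)\le|B||Z|\rho.$$
So the middle norm is nonzero with probability at most $1-\Pp(\Omega)+2N|B||Z|\rho$. This tends to $0$ by (1).

\medskip
Finally, (\ref{eq:square}) shows that $\E\|S_{m,m'}(\psi_0)\|^2=o(N)$, and that $S_{0,m}(\psi_2)$ and $S_{m',n}(\psi_2)$ have mean square norm at most $CN\|\bar\psi_2\|^2$. Let $N\to\infty$ and then let $B$ increase to $Q$. This proves (3).
\end{proof}

\section{The end of the proof}\label{sec:end}

\begin{proof}[Proof of Lemma \ref{lem:heat}]
{\bf The action.} Let $(X,\eta)$ be the probability space of triples $(Y,\xi,z)$, where the following are chosen independently.
\begin{itemize}
\item $Y=(Y_s)_{s\in\cI}$ is a family of independent random subsets of $Q$. Each point belongs to $Y_s$ with probability $\rho_s$, independently of the others.
\item $\xi=(\xi_u)_{u\in Q}$ is a family of independent centered Gaussian vectors in $\R^K$, each with covariance $N^{-1}\operatorname{diag}(\lambda_1,\ldots,\lambda_K)$.
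\item $z$ is uniform in $\T^K$.
\end{itemize}
The {\bf shielded region} is $R=R(Y)=\bigcup_{s\in\cI}Y_sZ_s$. For a real vector $\phi\in\ell^2(Q)$, which may depend on $Y$, let $\xi(\phi)=\sum_u\phi(u)\xi_u$. This series converges in $L^2$ given $Y$. Let $Q$ act on $Y$ and $\xi$ by left translation, and define
$$g(Y,\xi,z)=\Big(gY,\ g\xi,\ z+\xi\big(1_{Q\setminus R}\,c(g^{-1})\big)\Big).$$
We have $R(gY)=gR(Y)$ and $(g\xi)(\phi)=\xi(g^{-1}\phi)$. Together with the identity $c((g'g)^{-1})=c(g^{-1})+g^{-1}c((g')^{-1})$, these show that the formula defines an action on a conull set. The action preserves $\eta$, because it is an extension of a Bernoulli shift by translations of the torus.

Put $\Theta(Y,\xi,z)=z$. Let $a_s=\rho_s^{-1}$ if $Y_s$ contains the identity, and $a_s=0$ otherwise. Conclusion (1) is clear.

\medskip\noindent{\bf Reduction to characters.} Fix $s<t$ in $\cI$, and write $m=sN$, $n=tN$ and $\rho=\rho_s$. The two terms in conclusion (2) are linear in $F$, and each has norm at most $\|F\|_1$. So it suffices to treat a character $\chi(z)=e^{2\pi i\,k\cdot z}$ with $k\in\Z^K$. Let $\gamma=2\pi^2\sum_{j}\lambda_jk_j^2$. Then $\mathsf H_{t-s}\chi=e^{-\gamma(t-s)}\chi$, and for fixed real $\phi\in\ell^2(Q)$,
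\begin{equation}\label{eq:gauss}
\int\chi(\xi(\phi))\,\mathrm d\eta=e^{-\gamma\|\phi\|^2/N}.
\end{equation}
Take the Markov walk to be independent of $(Y,\xi,z)$. From now on, $\E$ and $\Pp$ refer to the walk alone. By the definition of the action, $\mu_n(a_s\cdot(\chi\circ\Theta))=\chi(z)\,\Xi$, where
$$\Xi=\E\Big[\rho^{-1}\,1_{Y_s}(w_n^{-1})\ \chi\Big(\xi\big(1_{Q\setminus R}\,c(w_n^{-1})\big)\Big)\Big].$$
We must show that $\|\Xi-e^{-\gamma(t-s)}\|_1\to0$. To do so we compare $\Xi$ with
$$\Xi'=\E\Big[1_{\mathcal G}\ \rho^{-1}\,1_{Y_s}(w_n^{-1})\ \chi\Big(\xi\big(c(w_{m,n}^{-1})\big)\Big)\Big],\qquad\mathcal G=\{\mu_n(w_n)\le\rho/N\}.$$
By Lemma \ref{lem:shield}(2), $\Pp(\mathcal G)\to1$.

\medskip\noindent{\bf Claim 1.} $\|\Xi-\Xi'\|_1\to0$.

Fix a path of the walk, and put $y=w_n^{-1}$. Integrating against the weight $\rho^{-1}1_{Y_s}(y)$ is the same as conditioning on $y\in Y_s$. Under this conditioning, $R$ has the law of $yZ_s\cup R'$, where $R'$ is an unconditioned copy of the shielded region, independent of $\xi$ and of the walk. Set
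$$\Delta=1_{Q\setminus(yZ_s\cup R')}\,c(y)-c(w_{m,n}^{-1}).$$
By (\ref{eq:gauss}), the mean of $|\chi(\xi(\Delta))-1|^2$ over $\xi$ is $2(1-e^{-\gamma\|\Delta\|^2/N})$. So $\|\Xi-\Xi'\|_1$ is at most $1-\Pp(\mathcal G)$ plus the mean of $\big(2-2e^{-\gamma\|\Delta\|^2/N}\big)^{1/2}$ over the walk and $R'$. It therefore suffices to show that $\|\Delta\|^2/N\to0$ in probability.

We have $c(y)=-y\,c(w_n)$. Since $w_{m,n}^{-1}=yw_m$, we also have $c(w_{m,n}^{-1})=-yw_m\,c(w_{m,n})$. Hence
$$\|\Delta\|\le\big\|1_{Q\setminus Z_s}\,c(w_n)-w_m\,c(w_{m,n})\big\|+\|1_{R'}\,c(y)\|.$$
The first term is $o(\sqrt N)$ in probability by Lemma \ref{lem:shield}(3). Any given point lies in $R'$ with probability at most $\sum_{r\in\cI}\rho_r|Z_r|$. So by (\ref{eq:square}) and Lemma \ref{lem:shield}(1), the second term has mean square at most $CN\sum_r\rho_r|Z_r|$, which tends to $0$. This proves the claim.

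\medskip\noindent{\bf Claim 2.} $\|\Xi'-e^{-\gamma(t-s)}\|_2\to0$.

The random objects $Y$ and $\xi$ are independent, and $\|c(g^{-1})\|=\|c(g)\|$. So by (\ref{eq:gauss}) and Lemma \ref{lem:cocycle}(1),
$$\int\Xi'\,\mathrm d\eta=\E\Big[1_{\mathcal G}\,e^{-\gamma\|c(w_{m,n})\|^2/N}\Big]\to e^{-\gamma(t-s)}.$$
To compute the second moment, take an independent copy $w'$ of the walk. The integral of $\rho^{-2}1_{Y_s}(w_n^{-1})1_{Y_s}((w_n')^{-1})$ is $\rho^{-1}$ if $w_n=w_n'$, and is $1$ otherwise. Therefore
$$\int|\Xi'|^2\,\mathrm d\eta\le\rho^{-1}\,\Pp\big(\mathcal G\cap\{w_n=w_n'\}\big)+\E\exp\Big(-\frac\gamma N\big\|c(w_{m,n}^{-1})-c((w_{m,n}')^{-1})\big\|^2\Big).$$
The first term equals $\rho^{-1}\E[1_{\mathcal G}\,\mu_n(w_n)]$, which is at most $1/N$. By the two parts of Lemma \ref{lem:cocycle}, the squared norm in the second term, divided by $N$, tends to $2(t-s)$ in probability. So the second term tends to $e^{-2\gamma(t-s)}$. This is the square of the limit of the mean, and the claim follows.

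\medskip
The two claims give conclusion (2). This finishes the proof of Lemma \ref{lem:heat}, and hence of Theorems \ref{thm:balls} and \ref{thm:walks}.
\end{proof}

\section{Groups for which the $L^1$ theorem holds}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Fix a pmp action $G\cc(X,\eta)$ and write $Tf=\mu f$. This is a self-adjoint Markov operator, and $-1$ is not in its spectrum because $\mu$ charges the identity. By Stein's theorem \cite{St61}, $T^{2n}f$ converges a.e.\ for every $f\in L^2$. Applying this to $f$ and $Tf$ shows that $T^nf$ converges a.e.\ to the projection of $f$ onto the invariant functions. By density and scaling, it now suffices to prove that
\begin{equation}\label{eq:weak}
\eta\{\sup_nT^nf>1\}\le C\|f\|_1\qquad\text{for all }f\ge0.
\end{equation}

Let $\Pi$ be the conditional expectation onto the $H$-invariant functions. It commutes with $T$ because $H$ is normal. By property (T), the representation of $G$ on $(I-\Pi)L^2$ has no almost invariant vectors. Hence $T$ has norm $r<1$ on this subspace, and
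\begin{equation}\label{eq:relgap}
(1-r^2)\|u-\Pi u\|_2^2\le\|u\|_2^2-\|Tu\|_2^2\qquad\text{for all }u\in L^2.
\end{equation}

Put $u_n=\min(T^nf,1)$ and $k_n=u_{n+1}-Tu_n$. Then $k_n\ge0$. By telescoping, $\sum_n\int k_n\le\sup_n\int u_n\le\|f\|_1$. Since $0\le u_n\le1$, we have $u_{n+1}^2-(Tu_n)^2\le2k_n$. Therefore
$$\sum_{n\ge0}\big(\|u_n\|_2^2-\|Tu_n\|_2^2\big)\le\|u_0\|_2^2+2\sum_n\int k_n\le3\|f\|_1.$$
By (\ref{eq:relgap}) and Chebyshev's inequality, the set where $|u_n-\Pi u_n|\ge1/2$ for some $n$ has measure at most $12\|f\|_1/(1-r^2)$. Outside this set, $T^nf>1$ implies $T^n\Pi f\ge\Pi u_n>1/2$.

On $H$-invariant functions, $T$ acts through the image $\bar\mu$ of $\mu$ in $G/H$. This group has polynomial growth, of degree $D$ say. Hebisch and Saloff-Coste \cite{HS93} proved that for $n\ge1$,
$$\bar\mu^{*n}(g)\le Cn^{-D/2}e^{-|g|^2/(Cn)},\qquad\bar\mu^{*n}(g)\ge C^{-1}n^{-D/2}e^{-C|g|^2/n},$$
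where $|g|$ is word length with respect to the support of $\bar\mu$, and the lower bound holds for $|g|\le n/C$. So there is an integer $J$ such that $\bar\mu^{*n}\le C\bar\mu^{*j}$ whenever $Jn\le j<2Jn$. Averaging over these $j$ gives
$$\sup_nT^n\Pi f\le C\sup_{n\ge1}\frac1n\sum_{j<n}T^j\Pi f.$$
By Hopf's maximal inequality, the right side exceeds $1/2$ on a set of measure at most $C\|f\|_1$. This proves (\ref{eq:weak}).
\end{proof}

\section{Two open problems}

Theorems \ref{thm:walks} and \ref{thm:positive} do not cover all hyperbolic groups. Our shields are small because the cocycle takes values in the regular representation, and we do not know how to shield a general cocycle. Does the $L^1$ theorem fail for every admissible random walk on a non-elementary hyperbolic group with the Haagerup property?

Theorem \ref{thm:positive} uses the finiteness of the support of $\mu$. For an arbitrary symmetric aperiodic measure on $\Z$, the averages $\mu^{*n}$ are pointwise ergodic in $L^p$ for $p>1$ \cite{BJR94}, and they are pointwise ergodic in $L^1$ if $\mu$ has finite variance \cite{BC99}. Is any such moment condition needed? Our construction says nothing about this, because $\Z$ has no walks of positive entropy with which to build a delay.

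\begin{thebibliography}{GMM18}
\small
\bibitem[Ag13]{Ag13} I. Agol. The virtual Haken conjecture. With an appendix by I. Agol, D. Groves and J. Manning. \emph{Doc. Math.} 18 (2013), 1045--1087.
\bibitem[AM15]{AM15} Y. Antol\'in and A. Minasyan. Tits alternatives for graph products. \emph{J. Reine Angew. Math.} 704 (2015), 55--83.
\bibitem[BB19]{BB19} L. Bowen and P. Burton. Failure of the $L^1$ pointwise ergodic theorem for $\mathrm{PSL}_2(\R)$. arXiv:1901.01299.
\bibitem[BC99]{BC99} A. Bellow and A. P. Calder\'on. A weak-type inequality for convolution products. In \emph{Harmonic Analysis and Partial Differential Equations}, 41--48. Univ. Chicago Press, 1999.
\bibitem[BJR94]{BJR94} A. Bellow, R. Jones and J. Rosenblatt. Almost everywhere convergence of convolution powers. \emph{Ergodic Theory Dynam. Systems} 14 (1994), 415--432.
\bibitem[BKS23]{BKS23} A. Bufetov, A. Klimenko and C. Series. Convergence of spherical averages for actions of Fuchsian groups. \emph{Comment. Math. Helv.} 98 (2023); arXiv:1805.11743.
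\bibitem[Bu02]{Bu02} A. Bufetov. Convergence of spherical averages for actions of free groups. \emph{Ann. of Math.} 155 (2002), 929--944.
\bibitem[BV97]{BV97} M. Bekka and A. Valette. Group cohomology, harmonic functions and the first $L^2$-Betti number. \emph{Potential Anal.} 6 (1997), 313--326.
\bibitem[Ca84]{Ca84} J. Cannon. The combinatorial structure of cocompact discrete hyperbolic groups. \emph{Geom. Dedicata} 16 (1984), 123--148.
\bibitem[CF10]{CF10} D. Calegari and K. Fujiwara. Combable functions, quasimorphisms, and the central limit theorem. \emph{Ergodic Theory Dynam. Systems} 30 (2010), 1343--1369.
\bibitem[Co93]{Co93} M. Coornaert. Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov. \emph{Pacific J. Math.} 159 (1993), 241--270.
\bibitem[EO18]{EO18} A. Erschler and N. Ozawa. Finite-dimensional representations constructed from random walks. \emph{Comment. Math. Helv.} 93 (2018), 555--586.
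\bibitem[FN98]{FN98} K. Fujiwara and A. Nevo. Maximal and pointwise ergodic theorems for word-hyperbolic groups. \emph{Ergodic Theory Dynam. Systems} 18 (1998), 843--858.
\bibitem[GMM18]{GMM18} S. Gou\"ezel, F. Math\'eus and F. Maucourant. Entropy and drift in word hyperbolic groups. \emph{Invent. Math.} 211 (2018), 1201--1255.
\bibitem[GTT18]{GTT18} I. Gekhtman, S. Taylor and G. Tiozzo. Counting loxodromics for hyperbolic actions. \emph{J. Topol.} 11 (2018), 379--419.
\bibitem[HS93]{HS93} W. Hebisch and L. Saloff-Coste. Gaussian estimates for Markov chains and random walks on groups. \emph{Ann. Probab.} 21 (1993), 673--709.
\bibitem[HW08]{HW08} F. Haglund and D. Wise. Special cube complexes. \emph{Geom. Funct. Anal.} 17 (2008), 1551--1620.
\bibitem[HW10]{HW10} F. Haglund and D. Wise. Coxeter groups are virtually special. \emph{Adv. Math.} 224 (2010), 1890--1903.
\bibitem[JRT94]{JRT94} R. Jones, J. Rosenblatt and A. Tempelman. Ergodic theorems for convolutions of a measure on a group. \emph{Illinois J. Math.} 38 (1994), 521--553.
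\bibitem[Ke59]{Ke59} H. Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7 (1959), 146--156.
\bibitem[KV83]{KV83} V. Kaimanovich and A. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983), 457--490.
\bibitem[NS94]{NS94} A. Nevo and E. M. Stein. A generalization of Birkhoff's pointwise ergodic theorem. \emph{Acta Math.} 173 (1994), 135--154.
\bibitem[Or68]{Or68} D. Ornstein. On the pointwise behavior of iterates of a self-adjoint operator. \emph{J. Math. Mech.} 18 (1968), 473--477.
\bibitem[Os65]{Os65} V. Oseledets. Markov chains, skew products and ergodic theorems for ``general'' dynamic systems. \emph{Theory Probab. Appl.} 10 (1965), 499--504.
\bibitem[Os09]{Os09} D. Osin. $L^2$-Betti numbers and non-unitarizable groups without free subgroups. \emph{Int. Math. Res. Not.} (2009), 4220--4231.
\bibitem[OW07]{OW07} Y. Ollivier and D. Wise. Kazhdan groups with infinite outer automorphism group. \emph{Trans. Amer. Math. Soc.} 359 (2007), 1959--1976.
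\bibitem[Ro62]{Ro62} G.-C. Rota. An ``Alternierende Verfahren'' for general positive operators. \emph{Bull. Amer. Math. Soc.} 68 (1962), 95--102.
\bibitem[St61]{St61} E. M. Stein. On the maximal ergodic theorem. \emph{Proc. Nat. Acad. Sci. U.S.A.} 47 (1961), 1894--1897.
\bibitem[Ta15]{Ta15} T. Tao. Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group. \emph{Forum Math. Sigma} 3 (2015), e27.
\end{thebibliography}

\end{document}
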